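\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremS}{Theorem}[section]
\newtheorem{propositionS}[theoremS]{Proposition}
\newtheorem{corollaryS}[theoremS]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarkS}[theoremS]{Remark}
\numberwithin{equation}{section}

\newcommand{\Db}{\operatorname{D^b}}
\newcommand{\DF}[1]{\operatorname{D}(\operatorname{coh}#1)}
\newcommand{\Ku}{\operatorname{Ku}}
\newcommand{\gdim}{\operatorname{gdim}}
\newcommand{\Cl}{\operatorname{Cliff}_0}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\End}{\mathcal{E}nd}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}
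\newcommand{\gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\newterm}{\textsf}

\title[Categorical representability of cubics via VGIT]{Categorical Representability of Cubic Hypersurfaces via Variation of Geometric Invariant Theory Quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Kuznetsov component of every smooth complex cubic $n$-fold embeds in the derived category of a smooth projective variety of dimension at most $n-\sqrt{3n/2}+O(1)$. For $n\geq 17$, every smooth cubic $n$-fold is therefore categorically representable in codimension two, and its Kuznetsov component occurs in the derived category of a rational $n$-fold. So the categorical obstruction to rationality vanishes for all these cubics. We also bound the geometric dimension of the Clifford category of a quadric bundle.
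\end{abstract}

\maketitle

\section{Introduction}

A central hope in the study of derived categories is that they can detect irrationality. Blowing up a smooth $n$-fold adds to its derived category only pieces which come from varieties of dimension at most $n-2$. For this reason Kuznetsov \cite{Kuz16} defined the \emph{geometric dimension}, $\gdim\cA$, of a category $\cA$ as the least dimension of a smooth projective variety whose derived category contains $\cA$ as an admissible subcategory. He proposed that components of geometric dimension greater than $n-2$, the ``Griffiths components,'' should obstruct rationality. Bernardara and Bolognesi \cite{BB12} call an $n$-fold \emph{categorically representable in codimension two} if it has a semi-orthogonal decomposition with no such component.

The basic test case is a smooth cubic $X\subset\PP^{n+1}$, for which
\[
 \Db(X)=\langle \Ku(X),\cO_X,\ldots,\cO_X(n-2)\rangle .
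\]
The Kuznetsov component $\Ku(X)$ is a fiber of the Landau-Ginzburg model which Ballard, Deliu, Favero, Isik and Katzarkov \cite{BDFIK17} showed to be homologically projectively dual to the third Veronese embedding. For $n=3$ it does not embed in the derived category of a curve, in agreement with the theorem of Clemens and Griffiths. For $n=4$ it is the K3 category of \cite{Kuz10}. For $n=5$, whether it embeds in the derived category of a threefold is Problem 25 of \cite{Prob26}.

In this paper, we settle the corresponding question in all large dimensions, and the answer is that the obstruction vanishes. We prove (Theorem \ref{thm: cubics}) that \emph{every} smooth cubic $n$-fold satisfies
\[
 \gdim \Ku(X)\leq n-c \qquad\text{for each integer } c\geq0 \text{ with } (c+1)(2c+13)\leq 3n .
\]
In particular, all smooth cubics of dimension $n\geq17$ are categorically representable in codimension two. Moreover, $\Ku(X)$ is then an admissible subcategory of a smooth projective \emph{rational} $n$-fold (Corollary \ref{cor: rational}). Hence no property shared by all admissible subcategories of rational $n$-folds can be used to prove that such a cubic is irrational.

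Specifically, a $k$-plane in $X$ determines a second phase of the Landau-Ginzburg model in which $k+2$ of the variables enter quadratically. This embeds $\Ku(X)$ in the derived category of a sheaf of even Clifford algebras on $\PP^{n-k}$. The obvious variety containing this category is a bundle of $k$-dimensional quadrics, which saves nothing. Generically, however, the Clifford algebra is a tensor product of $\lceil k/2\rceil$ quaternion algebras, so it is split by a product of conics of half that dimension. The work is to make this saving global, for arbitrary degenerations of the quadrics. We do so at the cost of one extra dimension (Theorem \ref{thm: clifford}). A discrepancy estimate replaces the Clifford algebra by an Azumaya algebra on an orbifold, and further wall-crossings replace the resulting orbifold by a variety.

Several ingredients have precedents. Cubics of small dimension were related to Clifford algebras, by projection from a line or a plane, in \cite{Kuz10,BMMS12,BLMS23,Liu25}. Our wall-crossing is a uniform substitute for the mutations used there, and follows the method of \cite{BFK19,BDFIK17}. For quadrics of corank at most one, the passage to a root stack is due to Kuznetsov \cite{Kuz08}; see also \cite{ABB14}. Our treatment of higher corank is modelled on complete quadrics, and is close in spirit to \cite{SVdB23}. Twisted sheaves were embedded in Severi-Brauer schemes by Bernardara \cite{Ber09}. The step which removes one involution is a form of the embedding of Krug, Ploog and Sosna \cite{KPS18}. Bergh, Lunts and Schn\"urer \cite{BLS16} embed the derived category of any smooth projective orbifold in that of a variety, but not with the control on dimension needed here.

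It was shown recently that categorical representability does not imply rationality. The examples include varieties with full exceptional collections \cite{Exc26} and cubic fourfolds in certain Hassett divisors \cite{OAI26}. Our result concerns every smooth member of the family, the very general one included.

We do not decide the rationality of any cubic. Our bound gives no representability in codimension two for $n\leq16$, so the question on fivefolds remains open. The method also does not reach smooth hypersurfaces of degree four or more, since projection from a linear subspace does not fiber them in quadrics.

\section{Background}

We work over $\mathbb C$. Varieties are connected, and $\Db$ denotes the bounded derived category of coherent sheaves.

\subsection{Derived categories of LG models}

Let a torus $G$ act on a smooth quasi-projective variety $Q$, and let $w$ be an invariant section of an equivariant line bundle. We write $\DF{[Q/G],w}$ for the derived category of coherent factorizations of $w$. If $G$ is replaced by $G\times\gm$, with the new factor acting trivially, and $w=0$ is regarded as a section of the identity character of that factor, we recover $\Db([Q/G])$. See \cite[Section 2.1]{BDFIK17}.

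\begin{proposition}\label{prop: local}
If $w\neq0$ and $U\subset Q$ is an invariant open subset containing the singular locus of $\{w=0\}$, then restriction is an equivalence $\DF{[Q/G],w}\cong\DF{[U/G],w}$.
\end{proposition}

\begin{proof}
Both sides are singularity categories of the zero locus \cite[Theorem 3.14]{PV11}, and these depend only on a neighborhood of the singular locus, as in \cite[Proposition 1.14]{Orl04}.
\end{proof}

\begin{theorem}\label{thm: orlov}
Let $X=\{f=0\}\subset\PP^{n+1}$ be a smooth cubic with $n\geq 2$, and let $\gm$ act on $\bA^{n+2}$ by dilation. Then $\Ku(X)\cong\DF{[\bA^{n+2}/\gm],f}$.
\end{theorem}

\begin{proof}
See \cite[Theorem 3.11]{Orl09}.
\end{proof}

\subsection{Semi-orthogonal decompositions}

\begin{definition}
The \newterm{geometric dimension} $\gdim\cA$ is the least dimension of a smooth projective variety $Y$ such that $\cA$ is equivalent to an admissible subcategory of $\Db(Y)$. A smooth projective $n$-fold $X$ is \newterm{categorically representable in codimension $c$} if $\Db(X)$ has a semi-orthogonal decomposition whose components have geometric dimension at most $n-c$.
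\end{definition}

\begin{lemma}\label{lem: saturated}
Let $X$ and $Y$ be smooth projective varieties and let $\cA\subset\Db(X)$ be admissible. Every fully-faithful exact functor $\cA\to\Db(Y)$ has admissible image.
\end{lemma}

\begin{proof}
The category $\cA$ is saturated, and saturated subcategories are admissible \cite{BK89,BvdB03}.
\end{proof}

\subsection{Elementary wall-crossings}

Let $Q$ and $G$ be as above and let $\lambda:\gm\to G$ be injective. Assume that the fixed locus $F$ of $\lambda$ is connected and that the subsets
\[
 Q^{+}=Q\setminus\{x\mid \lim_{s\to\infty}\lambda(s)x \text{ exists}\},\qquad
 Q^{-}=Q\setminus\{x\mid \lim_{s\to 0}\lambda(s)x \text{ exists}\}
\]
are open. For a linear action, $Q^+$ is thus the locus where some coordinate of positive weight is nonzero. Let $\eta^+$ be the sum of the positive weights of $\lambda$ on the normal bundle of $F$, and let $-\eta^-$ be the sum of the negative weights.

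\begin{theorem}\label{thm: vgit}
Let $w$ be a semi-invariant function whose character is trivial on $\lambda$. If $\eta^+\geq\eta^-$, there are fully-faithful functors
\[
 \DF{[Q^-/G],w}\to\DF{[Q^+/G],w},\qquad \Db([Q^-/G])\to\Db([Q^+/G]).
\]
\end{theorem}

\begin{proof}
This is the case of a torus in \cite[Theorem 3.5.2]{BFK19}. The invariant affine cover required there exists by Sumihiro's theorem.
\end{proof}

\subsection{Quadric bundles and Clifford algebras}\label{sec: quadrics}

Let $B$ be a smooth projective variety, $V$ a vector bundle of rank $r\geq3$, and $q$ a quadratic form on $V$ with values in a line bundle $L$. Let $\cQ$ be the zero scheme of $q$ in the bundle of lines $\PP(V)$. We call $q$ \newterm{flat} if it is nonzero on every fiber, and \newterm{regular} if $\cQ$ is a smooth hypersurface.

The even Clifford algebra $\Cl(V,q)$ has a filtration, functorial in $(V,q)$, with quotients $\Lambda^{2i}V\otimes L^{-i}$. Suppose that $q$ is everywhere nondegenerate. Then $\Cl(V,q)$ is Azumaya over its center. The center is $\cO$ for $r$ odd, and for $r$ even it is the \'etale double cover given by the signed discriminant. Over a field, $\Cl(V,q)$ is a tensor product, over its center, of $\lfloor (r-1)/2\rfloor$ quaternion algebras. See \cite{ABB14} and \cite[Chapter V]{Lam05}.

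\begin{theorem}\label{thm: kuznetsov}
Let $q$ be flat and regular, and put $\cC=\Cl(V,q)$. Then $\Db(\cQ)$ has a semi-orthogonal decomposition into $\Db(B,\cC)$ and $r-2$ copies of $\Db(B)$. Moreover,
\[
 \Db(B,\cC)\cong\DF{[V/\gm],q},
\]
where $\gm$ dilates the fibers of $V$. Every object of $\Db(B,\cC)$ is a perfect complex of $\cC$-modules.
\end{theorem}

\begin{proof}
The decomposition is \cite[Theorem 4.2]{Kuz08}, and the equivalence is the degree two case of \cite{BDFIK18}. Since $\cQ$ is smooth, any two objects have only finitely many nonzero Ext groups. Taking the second object to be a simple module at a point of $B$ gives the last statement.
\end{proof}

\begin{definition}
Let $\Delta$ be a simple normal crossing divisor on a smooth variety, and $M$ a symmetric matrix of functions near a point $b$. We say that $M$ is \newterm{$\Delta$-regular at $b$} if, for every nonzero $v\in\ker M(b)$, there is a tangent vector $\xi$ at $b$, tangent to all components of $\Delta$ through $b$, with $(\partial_\xi M)(v,v)\neq0$.
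\end{definition}

This condition is unaffected by a change of frame, by multiplication by a unit, and by splitting off a nondegenerate orthogonal summand. By the Jacobian criterion, $q$ is regular exactly when its matrix is $\emptyset$-regular at every point. Fewer than $c$ quadrics in $\PP^{c-1}$ always have a common zero, and this gives the following.

\begin{lemma}\label{lem: coordinates}
Let $M$ have size $c$, vanish at $b$, and be $\Delta$-regular at $b$. Then $c$ of its entries, together with equations of the components of $\Delta$ through $b$, are part of a system of local coordinates at $b$. \qed
\end{lemma}

\section{Clifford categories and VGIT}

In this section we realize the Clifford category of a quadric bundle on a variety whose dimension over the base is about half that of the quadrics.

\subsection{Geometric dimension from elementary wall-crossings}

We keep the notation of Section \ref{sec: quadrics}.

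\begin{theorem}\label{thm: clifford}
Let $q$ be a flat, regular quadratic form of rank $r\geq3$ on a smooth projective variety $B$, and assume that $q$ is degenerate at some point. Then
\[
 \gdim\Db(B,\Cl(V,q))\leq\dim B+\left\lfloor\frac{r+1}{2}\right\rfloor .
\]
\end{theorem}

The proof passes through stacks of the following kind, and is given after three lemmas.

\begin{definition}
A \newterm{$2$-orbifold} is a stack $[Z/T]$, where $T$ is a torus acting faithfully and properly on a smooth quasi-projective variety $Z$, every stabilizer is killed by $2$, and the quotient $Z/T$ is projective. It is \newterm{small} if the locus of nontrivial stabilizers has codimension at least two.
\end{definition}

The generic stabilizer of a $2$-orbifold is trivial. If $Z'\to Z$ is an equivariant projective surjection from a smooth variety, then $[Z'/T]$ is again a $2$-orbifold.

Let $\Delta$ be a simple normal crossing divisor on a smooth projective variety. By its \newterm{root stack} we mean the stack obtained by taking a square root of each component of $\Delta$. It is a $2$-orbifold. Each divisor $D$ supported on $\Delta$ gives a Cartier divisor $D/2$ on the root stack, and the push-forward of $\cO(D/2)$ to the variety is $\cO(\lfloor D/2\rfloor)$.

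\begin{lemma}\label{lem: nondegenerate}
Let $q$ be regular. There are a smooth projective birational model $B_0\to B$, a root stack $\cB_0$ over $B_0$ with projection $\pi:\cB_0\to B$, and a vector bundle $V_0\supset\pi^*V$ of rank $r$, such that $q$ extends to an everywhere nondegenerate $\pi^*L$-valued form on $V_0$ and the natural map
\[
 \Cl(V,q)\to\bR\pi_*\Cl(V_0,q)
\]
is an isomorphism.
\end{lemma}

\begin{proof}
By descending induction on $c$, we construct a smooth projective birational model $B_c\to B$, a simple normal crossing divisor $\Delta_c$ with root stack $\pi_c:\cB_c\to B$, and a rank $r$ bundle $V_c\supset\pi_c^*V$ on which $q$ takes values in $\pi_c^*L$. They will have the following properties.
\begin{enumerate}
 \item[(i)] The map $\Lambda^iV\to\bR\pi_{c*}\Lambda^iV_c$ is an isomorphism for all $i$.
 \item[(ii)] Each $b\in B_c$ has a neighborhood $U$, with $L$ trivialized, over which
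 \begin{equation}\label{eq: splitting}
  V_c=V'\perp\cN^{\oplus c'},\qquad c'\leq c .
 \end{equation}
 Here $V'$ is nondegenerate and $\cN$ is a line bundle on $\cB_c|_U$ with trivialized square. The form on $\cN^{\oplus c'}$ is given by a matrix $M$ of functions on $U$ which vanishes at $b$ and is $\Delta_c$-regular at $b$.
\end{enumerate}
For $c=r$ take $(B,\emptyset,V)$; property (ii) follows by completing squares. For $c=0$, property (ii) says that the form is nondegenerate, and (i) gives the required isomorphism by the filtration on the Clifford algebra. So let $c\geq1$ and assume that $(B_c,\Delta_c,V_c)$ is given.

\emph{The blow-up.} Consider on $\cB_c$ the ideal of minors of size $r-c+1$ of the form on $V_c$, and let $I\subset\cO_{B_c}$ be its push-forward. If $c'<c$ in \eqref{eq: splitting}, then $I$ is the unit ideal near $b$, and nothing below changes there. If $c'=c$, then $I|_U$ is generated by the entries of $M$. In particular $I\neq0$.

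We apply order reduction to the marked ideal $(I,1)$ with boundary $\Delta_c$ \cite[Theorem 3.69]{Kol07}. This is a sequence of blow-ups in smooth centers, possibly divisors. Each center lies in the zero locus of the current ideal and has simple normal crossings with the current boundary. After each blow-up, the exceptional divisor is added to the boundary and the pull-back of the ideal is divided once by its equation. The sequence ends with the unit ideal. Let $\sigma:B_{c-1}\to B_c$ be the composite and $\Delta_{c-1}$ the final boundary. Then $I\cdot\cO_{B_{c-1}}=\cO(-E)$ with $E$ supported on $\Delta_{c-1}$, and $\sigma$ lifts to $\rho:\cB_{c-1}\to\cB_c$.

The radical $K$ of $\rho^*V_c|_{E/2}$ is a subbundle: locally, it is the restriction of the second summand in \eqref{eq: splitting}. Let $V_{c-1}\subset\rho^*V_c(E/2)$ be the preimage of $K(E/2)$. Fix a point $b$ with $c'=c$. Over its neighborhood $U$ we have
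\begin{equation}\label{eq: new bundle}
 V_{c-1}=\rho^*V'\perp\bigl(\rho^*\cN(E/2)\bigr)^{\oplus c}.
\end{equation}
The form on the second summand has matrix $M/t$, where $t$ is a local equation of $E$. This matrix vanishes at no point, so its corank is at most $c-1$.

\emph{Property (ii).} After completing squares, it suffices to show that $M/t$ is $\Delta_{c-1}$-regular at each point over $b$. We check this for one blow-up at a time.

Let $p$ be a point of the center at which the current matrix $M$ is regular for the current boundary. Choose local coordinates $x_i,w_j,u_l$ at $p$ such that the boundary is $x_1\cdots x_{e'}=0$ and the center is
\[
 x_1=\cdots=x_e=w_1=\cdots=w_s=0,\qquad e\leq e'.
\]
As $M$ vanishes on the center, we can write $M=\sum_{i\leq e}x_iA_i+\sum_j w_jC_j$ with $A_i$ and $C_j$ symmetric. The derivatives $\partial M/\partial u_l$ vanish at $p$. So regularity says that the quadrics $C_1(p),\ldots,C_s(p)$ have no common zero.

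The fiber over $p$ is a projective space with coordinates $(\xi:\omega)$. On it, the new matrix is $\sum\xi_iA_i(p)+\sum\omega_jC_j(p)$, up to a local trivialization of $\cO(1)$. A new boundary component which meets this fiber either contains it or cuts it in a hyperplane $\xi_i=0$. Hence the curve through a point $p'$ of the fiber obtained by varying $\omega_j$ lies in every boundary component through $p'$. Let $v\neq0$ lie in the kernel of the new matrix at $p'$. The derivative along this curve, evaluated on $v$, is a nonzero multiple of $C_j(p)(v,v)$. This is nonzero for some $j$, as required.

\emph{Property (i).} It suffices to show that $\Lambda^iV_c\to\bR\rho_*\Lambda^iV_{c-1}$ is an isomorphism over a neighborhood of $b$. By \eqref{eq: new bundle} and the projection formula, we need
\begin{equation}\label{eq: vanishing}
 \cO\xrightarrow{\ \sim\ }\bR\rho_*\cO(aE/2)\qquad\text{for }0\leq a\leq c .
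\end{equation}
Shrink $U$ so that $\cB_c|_U$ is the quotient of an affine scheme by a power of $\mu_2$. The characters of this group are represented by the bundles $\cO(D/2)$, where $D$ is a sum of distinct components of $\Delta_c$ through $b$. So \eqref{eq: vanishing} can be tested by twisting with these bundles and pushing forward to $U$. It becomes
\[
 \cO_U\xrightarrow{\ \sim\ }\bR\sigma_*\cO(H),\qquad H=\left\lfloor\tfrac12(aE+\sigma^*D)\right\rfloor .
\]
The Grothendieck dual of this map is $\bR\sigma_*\cO(K_{B_{c-1}/B_c}-H)\to\cO_U$. Now $\sigma$ is a log resolution of $I$ and $D$. By local vanishing \cite[Section 9.4]{Laz04}, the dual map is therefore the inclusion of the multiplier ideal
\[
 \mathcal J\bigl(I^{a/2}\cdot\cO(-D)^{1/2}\bigr)\subset\cO_U .
\]
By Lemma \ref{lem: coordinates}, after shrinking $U$, the ideal $I$ contains the ideal $I'$ of a smooth subvariety of codimension $c$ transverse to the strata of $\Delta_c$. Blowing up this subvariety resolves $I'$ and $D$, with discrepancy $c-1$. Since $\lfloor a/2\rfloor\leq c-1$, the multiplier ideal formed with $I'$ is trivial. The one formed with $I$ contains it, and \eqref{eq: vanishing} follows.
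\end{proof}

\begin{lemma}\label{lem: splitting}
Under the assumptions of Theorem \ref{thm: clifford}, there are a small $2$-orbifold $\cZ$ of dimension $\dim B+\lfloor(r+1)/2\rfloor$ and a fully-faithful functor $\Db(B,\Cl(V,q))\to\Db(\cZ)$.
\end{lemma}

\begin{proof}
Put $\cC=\Cl(V,q)$ and $j=\lfloor(r-1)/2\rfloor$, and take $\cB_0$ and $V_0$ from Lemma \ref{lem: nondegenerate}. Let $\cZ_0\to\cB_0$ be the spectrum of the center of $\Cl(V_0,q)$. Then $\Cl(V_0,q)$ is the push-forward of an Azumaya algebra $\cA$ on $\cZ_0$.

By Lemma \ref{lem: coordinates}, the locus in $B$ where $q$ has corank $c$ has codimension at least $c$. So the degeneracy locus is a nonempty divisor whose general points have corank one. At those points the discriminant has a simple zero, by the same lemma. Hence the signed discriminant is not a square, and $\cZ_0$ is connected. Thus $\cZ_0=[Z_0/T]$ is a $2$-orbifold.

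Over the function field of $\cZ_0$, the algebra $\cA$ is a tensor product of $j$ quaternion algebras. The product of their conics has a $T$-invariant closure in $Z_0\times(\PP^2)^j$. Let $Z_1$ be an equivariant projective resolution of this closure, and put
\[
 Z_2=\PP(\cO_{Z_1}\oplus\omega_{Z_1}),\qquad \cZ=[Z_2/T].
\]
This is a $2$-orbifold of dimension $\dim B+j+1$. If an involution in $T$ fixes a divisor in $Z_1$, it acts by $-1$ on $\omega_{Z_1}$ along that divisor. It then fixes only two points in each fiber of $Z_2$ there. So $\cZ$ is small.

The morphism $h:Z_2\to Z_0$ is a projective surjection of smooth varieties. Its general fiber is connected, and the structure sheaf of that fiber has no higher cohomology. Hence $\bR h_*\cO=\cO$, by \cite[Theorem 7.1]{Kol86} applied to smooth compactifications.

The algebra $h^*\cA$ is split at the generic point of $\cZ$. Choose a minimal left ideal there, and extend it to a saturated left ideal $\cS\subset h^*\cA$. This sheaf is reflexive. \'Etale locally, $h^*\cA$ is a matrix algebra and $\cS$ is its standard module tensored with a reflexive sheaf of rank one, which is invertible by smoothness. So $\cS$ is a vector bundle and $h^*\cA\cong\End(\cS)$. Writing $p:\cZ\to B$ for the projection, Lemma \ref{lem: nondegenerate} now shows that the algebra map $p^*\cC\to\End(\cS)$ induces
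\begin{equation}\label{eq: end}
 \cC\xrightarrow{\ \sim\ }\bR p_*\End(\cS).
\end{equation}

The functor $\mathcal F\mapsto\mathbf{L}p^*\mathcal F\otimes^{\mathbf L}_{p^*\cC}\cS$ on right $\cC$-modules has right adjoint $\bR p_*\mathcal{H}om(\cS,-)$. The unit of this adjunction is local on $B$, and at $\mathcal F=\cC$ it is \eqref{eq: end}. So it is an isomorphism on all perfect complexes. By Theorem \ref{thm: kuznetsov}, these are all of $\Db(B,\cC)$.
\end{proof}

\begin{lemma}\label{lem: untwist}
For every small $2$-orbifold $\cZ$, there are a smooth projective variety $Y$ birational to $\cZ$ and a fully-faithful functor $\Db(\cZ)\to\Db(Y)$.
\end{lemma}

\begin{proof}
Write $\cZ=[Z/T]$. Let $o$ be the largest order of a stabilizer, and let $\Sigma\subset Z$ be the locus where it is attained. Only finitely many stabilizers occur, so $\Sigma$ is a finite disjoint union of fixed loci of subgroups of order $o$. We use induction on $o$, and then on the number of connected components of $\Sigma$. If $o=1$, take $Y=Z/T$.

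Otherwise, choose $g\neq1$ in the stabilizer of a point of $\Sigma$. Let $F$ be the component of $Z^g$ through that point, and $J$ its ideal. Then $F$ is smooth, $T$-invariant, of codimension $c\geq2$, and contains a component of $\Sigma$. The element $g$ acts by $-1$ on the normal bundle $N$ of $F$.

\emph{The wall-crossing.} Consider the deformation to the normal cone
\[
 P=\operatorname{Spec}_Z\cO_Z[u,Ju^{-1}].
\]
It is smooth and quasi-projective, with $\{u\neq0\}=Z\times\gm$ and $\{u=0\}=N$. Let $\gm$ act with weight $-1$ on the coordinate $u$ and weight $1$ on the coordinates $Ju^{-1}$. The involution $\gamma=(g,-1)\in T\times\gm$ acts freely where $u\neq0$, and fixes the smooth divisor $N$ pointwise. So
\[
 Q=P/\langle\gamma\rangle
\]
is smooth, and it carries an action of the torus $G=(T\times\gm)/\langle\gamma\rangle$.

Let $\lambda:\gm\to G$ be the inclusion of the second factor. Its fixed locus is the zero section $F\subset N$. The normal weights are $1$, repeated $c$ times, and $-2$, from the coordinate $u^2$. Thus $\eta^+=c\geq2=\eta^-$. We have $Q^-=\{u^2\neq0\}$, so $[Q^-/G]=\cZ$. We also have $Q^+=P^\circ/\langle\gamma\rangle$, where $P^\circ$ is the complement of the zero locus of $Ju^{-1}$. Theorem \ref{thm: vgit} gives a fully-faithful functor
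\[
 \Db(\cZ)\to\Db(\cZ'),\qquad \cZ'=[Q^+/G].
\]

\emph{The new stack.} The variety $P^\circ$ is a $T$-equivariant $\gm$-torsor over $\Bl_FZ$. Hence $G$ acts properly on $Q^+$, with projective quotient $(\Bl_FZ)/T$. Away from $u=0$, the stack $\cZ'$ is $[(Z\setminus F)/T]$. At a nonzero vector $v\in N_x$, the stabilizer in $G$ is $T_{[v]}/\langle g\rangle$, where $T_{[v]}\subset T_x$ is the subgroup preserving the line through $v$. This group is killed by $2$ and has order at most $o/2$. So $\cZ'$ is a $2$-orbifold birational to $\cZ$. Its locus of stabilizers of order $o$ is $[(\Sigma\setminus F)/T]$, which has fewer components than $\Sigma$.

It remains to see that $\cZ'$ is small. Since $\cZ$ is small, the only divisor to consider is $N\setminus F$. Suppose that $(h,s)\in T\times\gm$ fixes it pointwise. Then $h$ fixes $F$ pointwise, so $h^2=1$, and $h$ acts on $N$ by the scalar $s^{-1}=\pm1$. An automorphism of finite order of $Z$ which fixes a point, and acts trivially on the tangent space there, is the identity. Applying this to $h$ or to $hg$ gives $(h,s)\in\langle\gamma\rangle$. So $\cZ'$ is small, and the induction proceeds.
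\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: clifford}]
Lemmas \ref{lem: splitting} and \ref{lem: untwist} give a fully-faithful functor from $\Db(B,\Cl(V,q))$ to $\Db(Y)$, where $Y$ is smooth and projective of the stated dimension. Its image is admissible by Theorem \ref{thm: kuznetsov} and Lemma \ref{lem: saturated}.
\end{proof}

\subsection{First examples: quadric bundles and intersections of quadrics}

\begin{corollary}
For $q$ as in Theorem \ref{thm: clifford} with $r\geq 4$, the quadric bundle $\cQ$ is categorically representable in codimension $\lfloor r/2\rfloor-2$. This is at least two when the fibers have dimension at least six.
\end{corollary}

\begin{proof}
Combine Theorems \ref{thm: kuznetsov} and \ref{thm: clifford} with $\dim\cQ=\dim B+r-2$.
\end{proof}

\begin{corollary}
Let $X\subset\PP^{r-1}$ be a smooth complete intersection of $s\geq2$ quadrics, with $r\geq2s$. The orthogonal to $\cO_X(1),\ldots,\cO_X(r-2s)$ in $\Db(X)$ has geometric dimension at most $s+\lfloor(r-1)/2\rfloor$.
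\end{corollary}

\begin{proof}
By Homological Projective Duality for the second Veronese embedding \cite[Section 5]{Kuz08}, this orthogonal is the Clifford category of the linear system $\PP^{s-1}$ of quadrics through $X$. The form is flat and regular because $X$ is a smooth complete intersection, and its discriminant has positive degree. Now apply Theorem \ref{thm: clifford}.
\end{proof}

\section{Categorical representability for cubic hypersurfaces}

Let $X=\{f=0\}\subset\PP^{n+1}$ be a smooth cubic with $n\geq4$, and let $\Pi\subset X$ be a linear subspace of the largest possible dimension $k$. Then $1\leq k\leq n/2$. Put $m=n-k$, and choose coordinates $y_0,\ldots,y_m,z_0,\ldots,z_k$ with $\Pi=\{y=0\}$. Since $f(0,z)=0$, the expression
\[
 w(y,z,t)=t^{-1}f(ty,z)
\]
is a polynomial. It is homogeneous of degree two in $(z,t)$, and it defines an $\cO(1)$-valued quadratic form $q$ on the bundle $V=\cO^{\oplus(k+1)}\oplus\cO(-1)$ over $\PP^m$.

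The associated quadric bundle is $\Bl_\Pi X$, so $q$ is regular. If $q$ vanished on the fiber over $y$, the span of $\Pi$ and $y$ would be a $(k+1)$-plane in $X$. So $q$ is flat. Its discriminant has degree $k+4$, so it is degenerate at some point.

\begin{propositionS}\label{prop: phase}
There is a fully-faithful functor $\Ku(X)\to\Db(\PP^m,\Cl(V,q))$.
\end{propositionS}

\begin{proof}
Let $G=\gm^2$ act on $Q=\bA^{m+1}\times\bA^{k+1}\times\bA^1$ by
\[
 (\alpha,\beta)\cdot(y,z,t)=(\alpha y,\ \beta z,\ \alpha^{-1}\beta t).
\]
Then $w$ is semi-invariant with character $\alpha\beta^2$. This character is trivial on $\lambda(s)=(s^2,s^{-1})$, which acts on $y$, $z$ and $t$ with weights $2$, $-1$ and $-3$. Thus
\[
 Q^+=\{y\neq0\},\qquad Q^-=\{(z,t)\neq0\},\qquad \eta^+=2(m+1),\qquad\eta^-=k+4 .
\]
We have $\eta^+-\eta^-=2n-3k-2\geq n/2-2\geq0$. By Theorem \ref{thm: vgit}, $\DF{[Q^-/G],w}$ embeds in $\DF{[Q^+/G],w}$.

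The first factor of $G$ acts freely on $Q^+$, with quotient the total space of $V$. The second factor dilates its fibers. So $\DF{[Q^+/G],w}\cong\Db(\PP^m,\Cl(V,q))$ by Theorem \ref{thm: kuznetsov}.

At a point of $Q^-$ with $t=0$, we have $z\neq0$ and
\[
 \frac{\partial w}{\partial y_i}(y,z,0)=\frac{\partial f}{\partial y_i}(0,z).
\]
These do not all vanish, because $X$ is smooth and the derivatives $\partial f/\partial z_j$ vanish along $\Pi$. By Proposition \ref{prop: local}, we may therefore replace $Q^-$ by $\{t\neq0\}$. Setting $t=1$ leaves the subgroup $\alpha=\beta$, acting on $\bA^{n+2}$ by dilation, and the potential $f$. So $\DF{[Q^-/G],w}\cong\Ku(X)$ by Theorem \ref{thm: orlov}.
\end{proof}

\begin{theoremS}\label{thm: cubics}
Let $X$ be a smooth complex cubic hypersurface of dimension $n\geq4$.
\begin{itemize}
 \item If $X$ contains a $k$-plane, then $\gdim\Ku(X)\leq n+1-\lfloor k/2\rfloor$.
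 \item If $c\geq0$ is an integer with $(c+1)(2c+13)\leq3n$, then $\gdim\Ku(X)\leq n-c$, and $X$ is categorically representable in codimension $c$.
\end{itemize}
In particular, every smooth cubic of dimension at least $17$ is categorically representable in codimension two.
\end{theoremS}

\begin{proof}
For the first statement we may take $k$ maximal. By Proposition \ref{prop: phase}, Lemma \ref{lem: saturated}, and Theorem \ref{thm: clifford} with $r=k+2$,
\[
 \gdim\Ku(X)\leq(n-k)+\left\lfloor\frac{k+3}{2}\right\rfloor=n+1-\left\lfloor\frac k2\right\rfloor .
\]
By \cite[Th\'eor\`eme 2.1]{DM98}, every cubic in $\PP^{n+1}$ contains a $k$-plane when $(k+1)(n+1-k)\geq\binom{k+3}{3}$, that is, when $k(k+11)\leq6n$. For $k=2c+2$ this reads $(c+1)(2c+13)\leq3n$, and the bound becomes $n-c$. The other components of $\Db(X)$ are generated by exceptional line bundles, so they have geometric dimension zero. For $c=2$ the condition is $n\geq17$.
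\end{proof}

\begin{corollaryS}\label{cor: rational}
For every smooth cubic $X$ of dimension $n\geq17$, the category $\Ku(X)$ is an admissible subcategory of the derived category of a smooth projective rational $n$-fold.
\end{corollaryS}

\begin{proof}
Embed $\Ku(X)$ in $\Db(Y)$ with $\dim Y\leq n-2$. A general projection makes $Y$ birational to a subvariety $Y_0\subset\PP^n$. Fix an embedding $Y\subset\PP^M$. The inverse map $Y_0\dashrightarrow Y$ is the restriction of a rational map $\PP^n\dashrightarrow\PP^M$ defined at the generic point of $Y_0$. Resolve the indeterminacy of this map, and then take an embedded resolution of the strict transform of $Y_0$. We obtain a smooth projective rational $n$-fold $W$, a smooth subvariety $Y'\subset W$ of codimension at least two, and a birational morphism $Y'\to Y$. Pull-back and the blow-up formula \cite{Orl92} give fully-faithful functors
\[
 \Ku(X)\to\Db(Y)\to\Db(Y')\to\Db(\Bl_{Y'}W).
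\]
The image is admissible by Lemma \ref{lem: saturated}.
\end{proof}

\begin{remarkS}
The middle cohomology of $X$ has Hodge level $n-2\lfloor(n+1)/3\rfloor$. By additivity of Hochschild homology, this is a lower bound for $\gdim\Ku(X)$. We do not know where between this bound and that of Theorem \ref{thm: cubics} the true value lies for a very general cubic.
\end{remarkS}

\end{document}
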